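\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Perron--Frobenius in Near-Linear Time for Arbitrary Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We approximate the spectral radius of any non-negative matrix in near-linear time, and solve the associated M-matrix systems to entrywise accuracy. Earlier near-linear bounds depend on a condition number that can be exponential even for unweighted graphs. Our algorithm uses shifted vertex copies for sums over walks, resembling those of Li, Li, and Zhang (2026) for shortest paths.
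\end{abstract}

\section{Introduction}

We study two basic problems on a non-negative $n\times n$ matrix $A$: computing its spectral radius $\rho(A)$, and evaluating $(I-A)^{-1}b=\sum_t A^tb$ when $\rho(A)<1$. For a directed graph, the first is the growth rate of the number of walks. The second includes Katz centrality and the Leontief input--output model. Throughout, the \emph{size} $m$ of a matrix is its number of rows plus its number of nonzero entries.

Building on directed Laplacian solvers~\cite{CKP16,CKP17}, Ahmadinejad, Jambulapati, Saberi, and Sidford~\cite{AJSS19} gave algorithms for both problems. With the solver of~\cite{CKK18}, they run in time $m\polylog(n\kappa/\varepsilon)$, where $\kappa$ is the ratio between the extreme entries of the Perron vectors in the first problem, and the norm of $(I-A)^{-1}$ in the second. Unfortunately, $\log\kappa$ can be linear in $n$. Arrange $k$ layers of two vertices and then $k$ layers of one vertex in a cycle, and join each layer completely to the next. This unweighted graph has spectral radius $\sqrt2$, and the entries of its Perron vector differ by a factor $2^{n/6}$. To our knowledge, the best bounds valid for all graphs are those of general linear algebra, roughly $mn$ or $n^\omega$ arithmetic operations.

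Recent work treats solutions of exponential range when $I-A$ is diagonally dominant. Ghadiri, Nguyen, and Yang~\cite{GNY25} obtain entrywise approximations in $mn^{1+o(1)}$ time for polynomially conditioned systems, and Farfan, Ghadiri, and Yang~\cite{FGY25} obtain $m^{1+o(1)}$ time for symmetric ones. If we regard $-\log A(u,v)$ as an edge length, diagonal dominance corresponds to non-negative lengths, and general matrices correspond to negative lengths. For shortest paths with negative real lengths, the $O(mn)$ bound was broken by Fineman~\cite{Fin24}. It was then reduced to $n^{2+o(1)}$ by Li, Li, and Zhang~\cite{LLZ26}, who refine~\cite{LLRZ26}, and independently by Khanna and Song~\cite{KS26}, and finally to $m^{1+o(1)}$~\cite{HLLZ26}.

The idea behind~\cite{LLZ26} is that a few \emph{shifted copies} of each vertex let paths with negative edges be simulated by paths without them. We use similar copies for sums over walks and remove the dependence on $\kappa$.\footnote{Time counts arithmetic operations and comparisons on real numbers, as in~\cite{AJSS19,CKK18}. For convenience we also allow $\exp$ and $\log$. We do not analyze bit complexity.}

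\begin{theorem}\label{thm:perron}
Let $A$ be a non-negative matrix whose nonzero entries differ by a factor of at most $U\ge2$, and let $\varepsilon\in(0,1/2]$. There is a randomized algorithm that runs in $m\polylog((n\log U)/\varepsilon)$ time and, with high probability, computes $\rho(A)$ up to a factor $e^{\pm\varepsilon}$. If $A$ is irreducible, it also returns a vector $h>0$ with
\[
e^{-\varepsilon}\rho(A)\,h\le Ah\le e^{\varepsilon}\rho(A)\,h .
\]
\end{theorem}

Inequalities between vectors or matrices are entrywise. The vector $h$ certifies the estimate of $\rho(A)$ from both sides. It is also the exact Perron vector of a matrix whose entries are within a factor $e^{\pm\varepsilon}$ of those of $A$.

\begin{theorem}\label{thm:solve}
Let $\gamma,\varepsilon\in(0,1/2]$, let $A$ be a non-negative matrix with entries at most $U\ge2$ and $\rho(A)\le e^{-\gamma}$, and let $b\ge0$. There is a randomized algorithm that runs in $m\polylog((n\log U)/(\gamma\varepsilon))$ time and, with high probability, returns $y$ with
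\[
e^{-\varepsilon}(I-A)^{-1}b\le y\le(I-A)^{-1}b .
\]
\end{theorem}

\begin{corollary}\label{cor:real}
The dependence on $U$ in Theorem~\ref{thm:solve} can be replaced by one call to real-weighted single-source shortest paths. With~\cite{HLLZ26}, the total time is $m^{1+o(1)}\polylog(1/(\gamma\varepsilon))$.
\end{corollary}

\section{Preliminaries}

We identify a non-negative matrix $A$ with a weighted directed graph on its index set $V$. The \emph{weight} $A(W)$ of a walk $W$ is the product of its edge weights, so a walk with one vertex has weight $1$. The entry $G_A(u,v)$ of $G_A=\sum_{t\ge0}A^t$ is the total weight of the walks from $u$ to $v$. All entries are finite exactly when $\rho(A)<1$, and then $G_A=(I-A)^{-1}$. For $X\subseteq V$, we write $A[X]$ for the principal submatrix and set $\vol(X)=\sum_{v\in X}(1+\text{out-degree}(v))$. Thus $\vol(V)=m$, and $A[X]$ has size at most $\vol(X)$.

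The symbol $\log$ denotes the binary logarithm. Let $N=(m\log U)/(\gamma\varepsilon)$ for the original input, with $\gamma=1$ in Theorem~\ref{thm:perron}. The notation $\tilde O(\cdot)$ hides factors $\polylog N$. Every randomized step is amplified to fail with probability $N^{-c}$ for a large constant $c$, so by a union bound we may assume that all of them succeed.

\begin{lemma}\label{lem:basic}
Let $\rho(A)<1$ and $G=G_A$. For all $u,v,w\in V$,
\begin{enumerate}
\item $G(u,v)\,G(v,w)\le G(v,v)\,G(u,w)$,
\item $G(v,v)\le n/(1-\rho(A))$, and
\item if the entries of $A$ are at most $a\ge1$ and the diagonal entries of $G$ are at most $T$, then $G(u,v)\le(naT)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the weight of the walks from $u$ that end at their first visit to $v$. Then $G(u,v)=F\cdot G(v,v)$ and $G(u,w)\ge F\cdot G(v,w)$, which gives (1). For (2), the trace of $G$ is the sum of $1/(1-\lambda)$ over the eigenvalues $\lambda$ of $A$, and each term has modulus at most $1/(1-\rho(A))$. For (3), split a walk at its last visit to $u$, take one step, and repeat. This encodes the walk as one of at most $n^n$ simple paths, together with a closed walk at each vertex of that path.
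\end{proof}

For a vector $h>0$, the \emph{rescaled} matrix $A_h(u,v)=A(u,v)h(v)/h(u)$ satisfies $G_{A_h}(u,v)=G_A(u,v)h(v)/h(u)$. In particular, rescaling does not change the diagonal of $G_A$.

\begin{definition}
Let $T\ge2$. A matrix $A$ is \emph{$T$-bounded} if every entry of $G_A$ is at most $T$. A vector $h>0$ is a \emph{$T$-potential} for $A$ if $A_h$ is $T$-bounded.
\end{definition}

Transposes and principal submatrices of $T$-bounded matrices are $T$-bounded. Just as distances give potentials for shortest paths, approximate sums give $T$-potentials.

\begin{lemma}\label{lem:potential}
Suppose that $\rho(A)<1$ and that the diagonal entries of $G_A$ are at most $T$. Let $h^*=G_A\one$. Then every $h$ with $h^*/2\le h\le h^*$ is a $2T$-potential for $A$.
\end{lemma}
\begin{proof}
Summing Lemma~\ref{lem:basic}(1) over $w$ gives $G_A(u,v)h^*(v)\le Th^*(u)$.
\end{proof}

\subsection{Shifted Copies}

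Let $C_1,\dots,C_q$ be a list of nonempty subsets of $V$, called \emph{clusters}, which may overlap. A walk $(v_0,\dots,v_t)$ is \emph{covered} if there are labels $i_0\le\dots\le i_t$ with $v_s\in C_{i_s}$ for all $s$. The \emph{greedy labeling} gives each vertex in turn the smallest label allowed by the previous one. By induction, greedy labels are no larger than those of any valid labeling. Hence a walk is covered exactly when its greedy labeling succeeds.

Suppose that the clusters have union $V$. Given $\ell\ge1$, repeat the list $\ell$ times to obtain $C_1,\dots,C_{\ell q}$. For a matrix $B$ on $V$, the \emph{unfolding} $\hat B$ is defined as follows.
\begin{itemize}
\item There is a copy $v^i$ for each $i\le\ell q$ and $v\in C_i$. The \emph{first copy} of $v$ is the one with smallest $i$.
\item For each copy $u^i$ and each edge $(u,v)$, let $j$ be the smallest index with $i\le j\le\ell q$ and $v\in C_j$. If $j$ exists, add the edge $(u^i,v^j)$ of weight $B(u,v)$.
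\end{itemize}
A walk \emph{lifts} if it is covered by the repeated list.

\begin{lemma}\label{lem:copies}
The unfolding has size at most $\hat m=\ell\sum_{i\le q}\vol(C_i)$ and can be built in $\tilde O(\hat m)$ time. Moreover:
\begin{enumerate}
\item The entry of $G_{\hat B}\one$ at the first copy of $v$ is the total weight of the walks from $v$ that lift.
\item A walk that does not lift is a concatenation of $\ell$ uncovered walks and one further walk.
\item Given a $T$-potential $h_i$ for each $B[C_i]$, we can compute a $2T$-potential for $\hat B$ in $\tilde O(\hat m)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
A copy has at most as many out-edges as its original, and each index $j$ is found by binary search. Walks from a first copy follow the greedy labeling. They therefore correspond bijectively, with equal weights, to the walks that lift. This proves (1).

For (2), note that when the greedy labeling leaves one repetition of the list, it takes the smallest available label in the next, as if a new walk began there. Cut the walk at the $\ell-1$ vertices where this happens and at the vertex where the labels run out. On each of the first $\ell$ pieces, the greedy labeling for $C_1,\dots,C_q$ fails at the last vertex.

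For (3), give the copies with index $i$ the \emph{shift} $\Gamma^{-i}$, that is, set $\hat h(v^i)=\Gamma^{-i}h_i(v)$. Write $\hat B_{\hat h}=D+E$, where $D$ contains the edges between copies with the same index. Then $D$ is block diagonal with blocks $B[C_i]_{h_i}$, so it is $T$-bounded. Every edge of $E$ increases the index, so for $\Gamma\ge1$ the shifts divide its weight by at least $\Gamma$. Choose $\Gamma\ge1$ so that the entries of $E$ sum to at most $1/(2T)$. The entries of $G_{D+E}=\sum_{k\ge0}G_D(EG_D)^k$ are then at most $\sum_kT2^{-k}=2T$.
\end{proof}

\subsection{Solving with Additive Error}

We use one result from numerical linear algebra. It is stated in~\cite{AJSS19} for the expected residual, in terms of an oracle for row-column diagonally dominant systems. The form below follows from Markov's inequality and the near-linear-time implementation of that oracle in~\cite{CKK18}.

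\begin{theorem}[{Theorem 2 of~\cite{AJSS19}, with~\cite{CKK18}}]\label{thm:ajss}
Let $A\ge0$ have size $m$ and $\rho(A)<1$, and let $\kappa\ge\max(\|G_A\|_1,\|G_A\|_\infty)$. Given $b$ and $\xi\in(0,1/2]$, in $m\polylog(m\kappa/\xi)$ time one can compute $y$ such that $\|b-(I-A)y\|_2\le\xi\|b\|_2$ with at least constant probability.
\end{theorem}

\begin{lemma}\label{lem:additive}
Let $P$ be $T$-bounded of size $m$, and let $b\ge0$. In $\tilde O(m\polylog(T/\xi))$ time we can compute $z\ge0$ with $G_Pb-\xi\|b\|_1\one\le z\le G_Pb$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:ajss} with $\kappa=nT$ and accuracy $\xi/(2nT)$, and keep the smallest residual among $O(\log N)$ trials. Then $\|y-G_Pb\|_\infty\le\xi\|b\|_1/2$. Subtract $\xi\|b\|_1/2$ from every entry of $y$ and replace negative entries by zero.
\end{proof}

\section{Technical Overview}

Think of $-\log G_A(u,v)$ as a distance. The condition $\rho(A)<1$ plays the role of having no negative cycle, and a $T$-bounded matrix with polynomial $T$ is a graph whose distances are essentially non-negative. Our main task is to find a $T$-potential. A shortest-path potential does not suffice. In an unweighted graph scaled by $2/3$, every edge already has positive length, but the number of walks can make a distance as low as $-\Omega(n)$.

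Li, Li, and Zhang~\cite{LLZ26} use random sampling to make forward and backward searches small, and then add polylogarithmically many shifted copies of each vertex. A path through a suitably shifted copy has the same total length as the original path, but fewer negative edges. Our algorithm has a similar outline: sample, search in both directions, and solve an essentially non-negative instance on shifted copies. Two things change for sums. First, every walk must be represented at most once, whereas a shortcut edge duplicates the walks that it replaces. This is why each copy in Lemma~\ref{lem:copies} has only one way to follow an edge. Second, we must preserve almost all of the total weight, which may be spread over exponentially many walks.

For these reasons we do not use the shortcut edges of~\cite{LLZ26} or its recursive betweenness reduction. We select the copies by scaling and low-diameter decomposition, in the manner of the integer-weight algorithms~\cite{BNW22,BCF23}. Our clusters are analogues of the path covers of Haeupler, Jiang, and Saranurak~\cite{HJS25} and the padded decompositions of Li~\cite{Li25}, and our recursion has the same shape as theirs.

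One scaling step involves three matrices $P$, $B=\lambda P$, and $Q=\lambda^2P$. We know that $P$ is bounded and that $\rho(Q)<1$, and we want a potential for $B$. Suppose that the entries of $G_Q$ are at most $2^k$. We find clusters of diameter less than $k/4$ in the distance defined by $P$. Inside a cluster, the entries of $G_Q$ are at most $2^{k/2}$, since a heavier family of walks could be closed up to contradict Lemma~\ref{lem:basic}(2). We can therefore find potentials for the clusters recursively. After $\polylog N$ repetitions of the list, the walks that do not lift have $P$-weight about $2^{-2k}$ and $Q$-weight at most about $2^k$. Since $B(W)=\sqrt{P(W)Q(W)}$, the Cauchy--Schwarz inequality makes their $B$-weight negligible. This inequality, a form of Kingman's log-convexity~\cite{Kin61}, takes the place of an argument about one shortest path.

We also need an analogue of Dijkstra's algorithm, both to run the searches and to solve the unfolding. It must evaluate $G_Pb$ with \emph{relative} error for bounded $P$. We lower a threshold geometrically as in~\cite{GNY25}. As in~\cite{FGY25}, which introduced this distance for symmetric matrices, we use clusters of small diameter to keep the work local. These clusters have polylogarithmic diameter, so Lemma~\ref{lem:additive} suffices to find them and there is no circularity.

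\section{Rescaling Algorithm}

The algorithm consists of $O(\log N)$ iterations, each of which halves the logarithmic gap between the current matrix and a fixed target. The guarantee of one iteration is as follows.

\begin{theorem}\label{thm:iteration}
Let $P\ge0$ have size $m$, let $\lambda\ge1$, and put $Q=\lambda^2P$. Suppose that $\rho(Q)<1$ and that the diagonal entries of $G_Q$ are at most $T$. Given a $2T$-potential for $P$, we can compute a $2T$-potential for $\lambda P$ in $\tilde O(m\polylog(T\log(4\lambda)))$ time, with high probability.
\end{theorem}

We first derive the results of the introduction from Theorem~\ref{thm:iteration} and from the following lemma, which is proved in Section~\ref{sec:dijkstra}.

\begin{lemma}\label{lem:dijkstra}
Let $P$ be $T$-bounded of size $m$, let $b\ge0$, and let $\varepsilon\in(0,1/2]$. In $\tilde O(m\polylog(T/\varepsilon))$ time we can compute, with high probability, a vector $y$ with $(1-\varepsilon)G_Pb\le y\le G_Pb$.
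\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Let $Q=e^{\gamma/2}A$ and $T=4n/\gamma$. By Lemma~\ref{lem:basic}(2), the diagonal entries of $G_Q$ are at most $T$. Put $\tau_j=2^{-j}\ln(4nU)$ and $P_j=e^{-\tau_j}Q$. The row sums of $P_0$ are at most $1/2$, so $\one$ is a $2T$-potential for $P_0$. Theorem~\ref{thm:iteration} with $\lambda=e^{\tau_j/2}$ turns a $2T$-potential for $P_j$ into one for $P_{j+1}$. After $O(\log N)$ iterations we have $\tau_j\le\gamma/2$, so $A\le P_j$, and the current vector $h$ is a $2T$-potential for $A$. Finally, $(G_Ab)(u)=h(u)\,(G_{A_h}b')(u)$ for $b'(v)=b(v)/h(v)$. We apply Lemma~\ref{lem:dijkstra} to $A_h$ and $b'$ with accuracy $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
The lengths $w(u,v)=-\ln A(u,v)$ have no negative cycle because $\rho(A)<1$. One shortest-path computation gives $\phi$ with $w(u,v)+\phi(u)-\phi(v)\ge0$ on every edge. Rescaling by $h=e^{\phi}$ makes every entry at most $1$, so Theorem~\ref{thm:solve} applies with $U=2$.
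\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perron}]
Write $\rho=\rho(A)$. If the graph is acyclic then $\rho=0$. Otherwise, normalize the nonzero entries to lie in $[1,U]$, so that $\ln\rho\in[0,\ln(nU)]$.

Let $\gamma=\varepsilon/4$. To test a value $t$, run Theorem~\ref{thm:solve} on $A'=e^{-t}A$ and $b=\one$, with gap and accuracy $\gamma$. Accept if it stops within its time bound and returns $y>0$ with $A'y\le e^\gamma y$. Reject in all other cases. Acceptance proves $\ln\rho\le t+\gamma$, since the row sums of $A'_y$ are at most $e^\gamma$. If $\ln\rho\le t-\gamma$, then the test accepts with high probability, since $A'y\le A'G_{A'}\one\le G_{A'}\one\le e^\gamma y$. Thus, as long as the interval known to contain $\ln\rho$ is longer than $\varepsilon$, testing its midpoint shrinks it by a factor $3/4$. After $O(\log N)$ tests we have the required estimate.

Now let $A$ be irreducible, let $V=\{1,\dots,n\}$, and reset $\gamma=\varepsilon/(3n)$. Let $\rho_i$ be the spectral radius of $A[\{1,\dots,i\}]$, with $\rho_0=0$. Let $\tilde\rho_i$ be an estimate of it within $e^{\pm\gamma}$, computed when needed, and put $\mu_i=e^{-3\gamma(n-i)}\tilde\rho_n$. The inequality $\tilde\rho_i\ge\mu_i$ fails for $i=0$ and holds for $i=n$. Binary search therefore finds $i$ such that it fails for $i-1$ and holds for $i$. For $\mu=e^{-\gamma}\mu_i$ we obtain
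\[
\rho_{i-1}\le e^{-\gamma}\mu,\qquad \rho_i\ge\mu\ge e^{-\varepsilon}\rho .
\]
Define $z(i)=1$ and $z(v)=0$ for $v>i$. For $v<i$, let $z(v)$ be the weight in $A/\mu$ of the walks from $v$ that stay in $\{1,\dots,i-1\}$ until they end at $i$. Then $(Az)(v)=\mu z(v)$ for $v<i$. Also, $(Az)(i)/\mu$ is the weight of the first-return walks to $i$ in $A[\{1,\dots,i\}]/\mu$. If this weight were less than $1$, all sums over walks in that matrix would be finite, contradicting $\rho_i\ge\mu$. Hence $Az\ge\mu z$.

Let $\mu'=e^{2\varepsilon}\tilde\rho_n\in[e^{\varepsilon}\rho,e^{3\varepsilon}\rho]$ and $h^*=G_{A/\mu'}z$, which is positive by irreducibility. Since $A$ commutes with $G_{A/\mu'}$,
\[
\mu h^*\le Ah^*=\mu'(h^*-z)\le\mu'h^* .
\]
One application of Theorem~\ref{thm:solve}, to $A[\{1,\dots,i-1\}]/\mu$, approximates $z$. A second, to $A/\mu'$, gives $h$ with $e^{-2\varepsilon}h^*\le h\le h^*$. Then $e^{-3\varepsilon}\rho h\le Ah\le e^{5\varepsilon}\rho h$, and it remains to replace $\varepsilon$ by $\varepsilon/5$.
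\end{proof}

\subsection{Covers from Forward and Backward Searches}

This subsection constructs the clusters. We will use the construction twice, with different implementations of its searches.

\begin{definition}
A list $C_1,\dots,C_q$ is a \emph{$(\beta,\Delta,\sigma)$-cover} of a matrix $P$ of size $m$ if
\begin{enumerate}
\item[(C1)] the uncovered walks, over all endpoints, have total weight at most $\beta$,
\item[(C2)] $G_P(u,v)\ge2^{-\Delta}$ whenever $u$ and $v$ lie in a common cluster, and
\item[(C3)] $\sum_i\vol(C_i)\le(1+\sigma)m$.
\end{enumerate}
\end{definition}

If $\beta<1$, then (C1) forces every vertex to lie in some cluster. A \emph{search of range $\Delta$ in $Y\subseteq V$} takes $S\subseteq Y$ and returns $\tilde f\ge0$ with $(f-2^{-\Delta})/2\le\tilde f\le f$. Here $f(v)=\sum_{s\in S}G_{P[Y]}(s,v)$ for a \emph{forward} search, and $f(v)=\sum_{s\in S}G_{P[Y]}(v,s)$ for a \emph{backward} search.

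\begin{lemma}\label{lem:cover}
Let $P$ be $T$-bounded of size $m$, and let $\beta,\sigma\in(0,1/2]$. With high probability, we can compute a $(\beta,\Delta,\sigma)$-cover with
\[
\Delta=O\big(\sigma^{-1}\log^2(2m)\cdot\log(2mT/\beta)\big).
\]
The algorithm makes searches of range $\Delta$ in sets whose volumes sum to $\tilde O(m)$, and takes $\tilde O(m/\sigma)$ additional time.
\end{lemma}
\begin{proof}
Fix the parameters
\begin{gather*}
H=\lceil7\log(2m)\rceil,\qquad K=\lceil4H/\sigma\rceil,\qquad L=1+5K(\lceil\log m\rceil+1),\\
\Lambda=4L+10K+8,\qquad R=\lceil\log(2Hm^5T^3/\beta)\rceil,\qquad\Delta=R\Lambda .
\end{gather*}
We describe how to split a nonempty set $Y$ of volume $\nu$. For $u,v\in Y$, let
\[
d_Y(u,v)=\frac1R\log\frac{T}{G_{P[Y]}(u,v)}\in[0,\infty].
\]
We drop the subscript while $Y$ is fixed. By Lemma~\ref{lem:basic}(1), $d$ satisfies the triangle inequality, and $d(v,v)\le1$ since $R\ge\log T$. Let $d(S,v)=\min_{s\in S}d(s,v)$ and $\Out(S,t)=\{v\in Y:d(S,v)\le t\}$. Define $\In(S,t)$ symmetrically. A walk $(v_0,\dots,v_k)$ in $Y$ is \emph{tame in $Y$} if $d(v_i,v_j)\le1$ for all $i\le j$.

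A forward search from $S$ gives the estimate $g(v)=-\frac1R\log(\tilde f(v)/T+2^{-\Delta})$. The argument of this logarithm is between $1/2$ and $2m$ times $2^{-R\min(d(S,v),\Lambda)}$. Since $R\ge\log(2m)$, for every $t\le\Lambda-2$ we have
\begin{equation}\label{eq:estimate}
d(S,v)\le t-1\ \Longrightarrow\ g(v)\le t\ \Longrightarrow\ d(S,v)\le t+1 .
\end{equation}
This statement and the next have symmetric versions for backward searches.

\begin{subclaim}\label{cl:grow}
For $t\le2L+4$, one forward search gives sets $Z,Z^+$ such that
\begin{enumerate}
\item $\Out(S,t)\subseteq Z\subseteq Z^+\subseteq\Out(S,t+5K)$,
\item $\vol(Z^+\setminus Z)\le\nu/K$, and
\item a tame walk stays in $Z^+$ after it visits $Z$.
\end{enumerate}
\end{subclaim}
\begin{proof}
Let $Z_j=\{v:g(v)\le t+1+3j\}$ for $0\le j\le K$. By~\eqref{eq:estimate}, $\Out(S,t)\subseteq Z_0$ and $Z_K\subseteq\Out(S,t+5K)$. If $j<K$, $u\in Z_j$, and $d(u,v)\le1$, then $d(S,v)\le t+3+3j$, so $v\in Z_{j+1}$. Take $(Z,Z^+)=(Z_j,Z_{j+1})$ for the $j$ that minimizes $\vol(Z_{j+1}\setminus Z_j)$.
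\end{proof}

We call this \emph{growing $S$ to radius $t$}. In the backward version, a tame walk stays in $Z^+$ up to its last visit to $Z$.

\begin{subclaim}\label{cl:split}
With $O(\log N)$ searches in $Y$, we can find a list of at most three subsets of $Y$, of total volume at most $(1+2/K)\nu$, that covers every tame walk. Each subset either has volume at most $0.9\nu$, or is marked as a cluster and satisfies $d(u,v)\le\Lambda$ for all of its vertices $u,v$.
\end{subclaim}
\begin{proof}
Sample $O(\log N)$ vertices of $Y$ independently, with probability proportional to volume, and search from each in both directions. Call $v$ \emph{out-light} if the estimate of $d(v,w)$ is at most $L+1$ for at most $60\%$ of the samples $w$. Define \emph{in-light} symmetrically, and call the remaining vertices \emph{heavy}. By Hoeffding's inequality, for every in-ball and out-ball of radius $L$ or $L+2$ around a vertex, the fraction of samples in the ball is within $0.1$ of its fraction of the volume. By~\eqref{eq:estimate}, an out-light $v$ therefore has $\vol(\Out(v,L))\le0.7\nu$, and symmetrically for in-light $v$. For a heavy $v$, both $\Out(v,L+2)$ and $\In(v,L+2)$ have volume greater than $\nu/2$. One of the following cases applies.

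\begin{enumerate}
\item \emph{The heavy vertices have volume at least $0.8\nu$.} For heavy $u$ and $v$, the balls $\Out(u,L+2)$ and $\In(v,L+2)$ intersect, so $d(u,v)\le2L+4$. Pick a heavy vertex $c$ and grow it to radius $2L+4$, obtaining $(Z_1,Z_1^+)$ forward and $(Z_2,Z_2^+)$ backward. Output the list
\[
Y\setminus Z_1,\qquad Z_1^+\cap Z_2^+,\qquad Z_1^+\setminus Z_2,
\]
and mark the middle set as a cluster. Going through $c$ shows that its distances are at most $2(2L+4+5K)=\Lambda$. The other two sets contain no heavy vertex, so each has volume at most $0.2\nu$. The total volume is at most $\nu+\vol(Z_1^+\setminus Z_1)+\vol(Z_2^+\setminus Z_2)$. A tame walk lies in the first set until it visits $Z_1$, and the rest of it lies in $Z_1^+$. That rest lies in $Z_2^+$ up to its last visit to $Z_2$, and in the third set afterwards.

\item \emph{The out-light vertices have volume at least $0.1\nu$.} Let $S$ be the set of out-light vertices and grow it to radius $t=1$. We maintain $\vol(Z)\ge0.1\nu$, which holds initially because $S\subseteq Z$. While $\vol(Z^+)>0.7\nu$, split $S$ into two halves, increase $t$ by $5K$, grow both halves to radius $t$, and keep the half whose set $Z$ has larger volume. The two new sets $Z$ together contain the old $Z^+$, so the invariant is preserved. After at most $\lceil\log m\rceil$ halvings, $S$ is a single out-light vertex and $t+5K\le L$, so the loop has stopped by then. Output the list $Y\setminus Z,\ Z^+$. Both sets have volume at most $0.9\nu$, and the other properties follow from Subclaim~\ref{cl:grow}.

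\item \emph{The in-light vertices have volume at least $0.1\nu$.} Proceed as in case (2) with backward searches, and output $Z^+,\ Y\setminus Z$.\qedhere
\end{enumerate}
\end{proof}

Start from the list consisting of $V$. In each round, replace every unmarked set by the nonempty sets that Subclaim~\ref{cl:split} gives for it, in order. Volumes of unmarked sets fall by a factor $0.9$ per round, so only clusters remain after $H$ rounds. The total volume never exceeds $(1+2/K)^Hm\le(1+\sigma)m$. This proves (C3) and the cost bounds, and shows that at most $2mH$ sets are split. Property (C2) holds because $G_P(u,v)\ge G_{P[Y]}(u,v)\ge T2^{-R\Lambda}$ within a cluster created from $Y$.

For (C1), consider a walk with the following property: for every set $Y$ that was split, each subwalk inside $Y$ is tame in $Y$. By induction on the rounds, this walk is covered. An uncovered walk therefore contains a subwalk from some $u$ to some $v$, inside some such $Y$, where $G_{P[Y]}(u,v)<T2^{-R}$. For fixed $Y,u,v$, the possible prefixes and the possible suffixes each have total weight at most $mT$. The uncovered walks thus have total weight at most
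\[
2mH\cdot m^2\cdot(mT)^2\cdot T2^{-R}\le\beta.\qedhere
\]
\end{proof}

\subsection{Dijkstra's Algorithm for Sums}\label{sec:dijkstra}

In this subsection we prove Lemma~\ref{lem:dijkstra}. After transposing, the task is to approximate the row vector $x=bG$, where $G=G_P$. Compute a $(1/4,\Delta,1/2)$-cover $C_1,\dots,C_q$ of $P$ by Lemma~\ref{lem:cover}. Here $q\le2m$ and $\Delta=\polylog(mT)$, so we can afford to implement the searches by Lemma~\ref{lem:additive} with $\xi=2^{-\Delta}/m$. Choose an integer $J=O(\Delta+\log(mT/\varepsilon))$ such that
\begin{equation}\label{eq:J}
\eta:=12m^2T\,2^{\Delta-J}\le\frac{\varepsilon}{6m^2JT}.
\end{equation}

We maintain three non-negative row vectors: the output $y$, the \emph{waiting} mass $r$, and the \emph{moving} mass $a$. Initially $r=b$ and $y=a=0$. While $r\ne0$, we run the following \emph{phase}.
\begin{enumerate}
\item Let $M=\max_vr(v)$ and $\theta=M/(4(q+1))$. Move every entry of $r$ that is at least $\theta$ into $a$.
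\item For $i=1,\dots,q$, let $a_i$ be the restriction of $a$ to $C_i$. If $a_i\ne0$, remove it from $a$ and do the first of the following that applies.
\begin{itemize}
\item \emph{Postpone.} If $\|a_i\|_1<\theta$, add $a_i$ to $r$.
\item \emph{Solve.} If index $i$ has been solved fewer than $J$ times, compute an approximation $z$ of $z^*=a_iG_{P[C_i]}$ by Lemma~\ref{lem:additive} with $\xi=2^{-J}$. Add $z$ to $y$, and add the restriction of $zP$ to $V\setminus C_i$ to $a$.
\item \emph{Discard.} Otherwise, delete $a_i$.
\end{itemize}
\item Move what remains of $a$ into $r$.
\end{enumerate}

\begin{subclaim}\label{cl:halve}
Each phase reduces $M$ by at least a factor $2$.
\end{subclaim}
\begin{proof}
Let $\mathcal W_i$ be the set of walks in which the greedy labeling gives every vertex except the last a label at most $i$, and gives the last vertex no such label. We claim that after index $i$, the entry $a(w)$ is at most $M$ times the weight of the walks in $\mathcal W_i$ that end at $w$. For $i=0$ these are the one-vertex walks, and the claim holds. To obtain $\mathcal W_i$ from $\mathcal W_{i-1}$, keep the walks that end outside $C_i$, and extend each of the others in all ways up to its first exit from $C_i$. No walk arises twice, since an extension begins at the first vertex with label $i$. The claim follows because $z\le z^*$.

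The walks in $\mathcal W_q$ are uncovered, so step (3) adds at most $M/4$ to an entry of $r$. Step (1) leaves less than $\theta$ in that entry, and postponing adds at most $q\theta$. The total is at most $M/2$.
\end{proof}

\begin{subclaim}\label{cl:time}
There are at most $3mJ$ solves and at most $3mJ$ discards. The total running time is $\tilde O(m\polylog(T/\varepsilon))$.
\end{subclaim}
\begin{proof}
The solves involve clusters of total volume at most $2mJ$, which bounds their number and their cost. Regard each nonzero entry of $b$, and each nonzero entry that a solve adds to $a$, as a token. There are at most $3mJ$ tokens. Tokens at the same coordinate of the same vector are merged.

A token moved in step (1) has value at least $\theta$. It is therefore destroyed by a solve or a discard at the first cluster containing its vertex. Hence each token moves at most once from $a$ to $r$ and at most once from $r$ to $a$. Every phase and every discard destroys a token. Store $r$ in a heap ordered by value, and store $a$ in a heap ordered by the next index whose cluster contains the vertex. Indices with $a_i=0$ are then skipped, and each token costs $\tilde O(1)$ time.
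\end{proof}

\begin{subclaim}
At termination, $(1-\varepsilon)x\le y\le x$.
\end{subclaim}
\begin{proof}
Consider $\Phi=y+(r+a)G$, which equals $x$ at the start and $y$ at the end. Moving mass between $r$ and $a$ leaves it unchanged. A discard lowers it by $eG$, where $e=a_i$. For a solve, splitting walks at their first exit from $C_i$ gives
\[
a_iG=z^*+(z^*P)|_{V\setminus C_i}\,G .
\]
So with $e=z^*-z\ge0$, a solve lowers $\Phi$ by a non-negative vector that is at most $e+ePG=eG$. In particular, $\Phi\le x$ at all times. Whenever index $i$ is handled we thus have $x\ge a_iG$, and (C2) gives
\begin{equation}\label{eq:lower}
x(w)\ge2^{-\Delta}\|a_i\|_1\qquad\text{for all }w\in C_i .
\end{equation}

We claim that $e\le\eta x$ in both cases. The vector $e$ is supported on $C_i$. For a solve, its entries are at most $2^{-J}\|a_i\|_1$, and~\eqref{eq:lower} applies directly. For a discard, the first solve of index $i$ took place at least $J$ phases earlier. By Subclaim~\ref{cl:halve}, the threshold was then at least $2^J\theta$, so~\eqref{eq:lower} gives $x(w)\ge2^{J-\Delta}\theta$ on $C_i$. On the other hand, $(r+a)G=\Phi-y$ never increases, and its entries were at most $mTM$ at the start of the current phase. Since $a_i\le a_iG$, the entries of $e$ are at most $mTM\le12m^2T\theta$. This proves the claim.

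Finally, Lemma~\ref{lem:basic}(1) gives $x(u)G(u,w)\le Tx(w)$ for all $u,w$, so $xG\le mTx$. By Subclaim~\ref{cl:time} and~\eqref{eq:J}, the total decrease of $\Phi$ is at most $6mJ\cdot\eta\cdot mTx\le\varepsilon x$.
\end{proof}

This proves Lemma~\ref{lem:dijkstra}.

\subsection{Completing the Rescaling}

It remains to prove Theorem~\ref{thm:iteration}. Rescale $P$, $B=\lambda P$, and $Q$ by the given potential, so that $P$ is $2T$-bounded. The diagonal of $G_Q$ is unchanged. It suffices to find a $2T$-potential for the rescaled $B$ and multiply the two potentials entrywise.

The entries of $Q$ are now at most $2\lambda^2T$. By Lemma~\ref{lem:basic}(3), the entries of $G_Q$ are at most $2^{k_0}$, where $k_0=n\log(2n\lambda^2T^2)$. Put
\[
\sigma=\frac1{2+\lceil\log k_0\rceil},\qquad s=\log(4mT).
\]
Fix a positive integer $\alpha=O(\sigma^{-1}\log^2(2m))$ such that Lemma~\ref{lem:cover} gives $\Delta\le\alpha(s+\log(1/\beta))$ for every principal submatrix of $P$.

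The procedure $\textsc{Rescale}(X,k)$ assumes that $Q[X]$ is $2^k$-bounded. It returns $h$ with
\begin{equation}\label{eq:goal}
h^*/2\le h\le h^*,\qquad\text{where }h^*=G_{B[X]}\one .
\end{equation}
By Lemma~\ref{lem:potential}, such an $h$ is a $2T$-potential for $B[X]$. The initial call is $\textsc{Rescale}(V,k_0)$.
\begin{enumerate}
\item[(R1)] If $k\le16\alpha s$, then $B[X]\le Q[X]$ is $2^{16\alpha s}$-bounded. Return the output of Lemma~\ref{lem:dijkstra} on $B[X]$ and $\one$ with accuracy $1/2$.
\item[(R2)] Otherwise, let $\beta=2^{-k/(8\alpha)}$ and compute a $(\beta,\Delta,\sigma)$-cover $C_1,\dots,C_q$ of $P[X]$. Implement each search by Lemma~\ref{lem:dijkstra} with accuracy $1/2$.
\item[(R3)] Call $\textsc{Rescale}(C_i,k/2)$ for every $i$, obtaining a $2T$-potential for $B[C_i]$.
\item[(R4)] Build the unfolding $\hat B$ of $B[X]$ with $\ell=16\alpha$ repetitions, and compute a $4T$-potential for it by Lemma~\ref{lem:copies}(3). Using this potential, approximate $G_{\hat B}\one$ by Lemma~\ref{lem:dijkstra} with accuracy $1/3$. Let $h(v)$ be the value at the first copy of $v$.
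\end{enumerate}

\begin{subclaim}
In step (R3), every $Q[C_i]$ is $2^{k/2}$-bounded.
\end{subclaim}
\begin{proof}
Let $u,v\in C_i$. Lemma~\ref{lem:basic}(1) with $w=u$ gives $G_{Q[X]}(u,v)\,G_{Q[X]}(v,u)\le T^2$. By (C2), $G_{Q[X]}(v,u)\ge G_{P[X]}(v,u)\ge2^{-\Delta}$. Therefore $G_{Q[C_i]}(u,v)\le G_{Q[X]}(u,v)\le T^22^\Delta$. Since $k>16\alpha s$, we have $\Delta\le\alpha s+k/8\le3k/16$ and $2\log T\le k/8$. Hence $T^22^\Delta\le2^{k/2}$.
\end{proof}

\begin{subclaim}
The vector returned in step (R4) satisfies~\eqref{eq:goal}.
\end{subclaim}
\begin{proof}
Fix $v\in X$, and let $\mathcal W$ be the set of walks in $X$ from $v$ that do not lift. By Lemma~\ref{lem:copies}(2) and (C1), their total $P$-weight is at most $\beta^\ell\cdot2nT=2nT\cdot2^{-2k}$. Their total $Q$-weight is at most $n2^k$, because $Q[X]$ is $2^k$-bounded. Every walk satisfies $B(W)=\sqrt{P(W)Q(W)}$, so the Cauchy--Schwarz inequality gives
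\[
\sum_{W\in\mathcal W}B(W)\le\Big(\sum_{W\in\mathcal W}P(W)\Big)^{1/2}\Big(\sum_{W\in\mathcal W}Q(W)\Big)^{1/2}\le\big(2n^2T\cdot2^{-k}\big)^{1/2}\le\frac14 .
\]
The last step uses $2^k>(4mT)^{16}$. Since $h^*(v)\ge1$, Lemma~\ref{lem:copies}(1) shows that the entry of $G_{\hat B}\one$ at the first copy of $v$ lies between $\frac34h^*(v)$ and $h^*(v)$. The computed value is between $\frac23$ of this entry and the entry itself.
\end{proof}

We finish with the running time. The recursion has depth at most $\lceil\log k_0\rceil\le1/\sigma$. By (C3), the total size of the instances grows by a factor of at most $1+\sigma$ per level, so every level has total size at most $3m$. Apart from its recursive calls, a call on an instance of size $m'$ does the following work. Step (R1) takes $\tilde O(m'(\alpha s)^{O(1)})$ time. Step (R2) takes $\tilde O(m'\sigma^{-1}\polylog(2T))$ time, since the cost of Lemma~\ref{lem:dijkstra} does not depend on the range of a search. Step (R4) solves one $4T$-bounded instance of size $O(\alpha m')$. Each of $1/\sigma$, $\alpha$, and $s$ is $\polylog(mT\log(4\lambda))$. Summing over the levels proves Theorem~\ref{thm:iteration}.

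\end{document}
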